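\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{qn}[theorem]{Question}
\newcommand{\Hyp}{\mathbf H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\epsilon}
\newcommand{\til}{\widetilde}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}
\title{Cannon-Thurston Maps in Pinched Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finitely generated torsion-free discrete group of isometries of a negatively pinched Hadamard 3-manifold admits a Cannon-Thurston map. It follows that its limit set is locally connected whenever it is connected. The proof uses no model for the geometry of degenerate ends.
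\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a \emph{pinched Hadamard 3-manifold}: a complete simply connected Riemannian 3-manifold whose sectional curvatures lie between two negative constants. Adding the sphere at infinity $\partial X$ turns $X$ into a closed ball. Let $\Gamma$ be a finitely generated torsion-free discrete group of isometries of $X$. The orbit of a point $o\in X$ accumulates on the \emph{limit set} $\Lambda\subset\partial X$.

Suppose that $\Gamma$ also acts on $\Hyp^3$ as a Kleinian group, with base point $o_0$ and limit set $\Lambda_0$. A \emph{Cannon-Thurston map} is a continuous extension of $go_0\mapsto go$ to $\Gamma o_0\cup\Lambda_0$. It is equivariant and carries $\Lambda_0$ onto $\Lambda$.

\smallskip
\noindent{\bf Motivation and Statement of Results:}\\
For $X=\Hyp^3$, Mj \cite{Mj1} constructed these maps for degenerate surface groups without accidental parabolics. With a theorem of Anderson and Maskit \cite{AM}, this showed that connected limit sets are locally connected. In \cite{Mj2} he treated all finitely generated Kleinian groups whose degenerate ends admit a Minsky model. On the other hand, Dular \cite{Du} has recently exhibited discrete, faithful, purely loxodromic actions of closed surface groups on a higher dimensional $\Hyp^n$ that have no Cannon-Thurston map. Constant curvature alone is therefore not enough.

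\begin{qn}
Is dimension three enough? That is, do Cannon-Thurston maps exist for actions on every pinched Hadamard 3-manifold?
\end{qn}

We answer this positively, allowing parabolics and compressible ends.

\smallskip
\noindent{\bf Theorem \ref{main}:} {\it Let $\Gamma$ be a finitely generated torsion-free discrete group of isometries of a pinched Hadamard 3-manifold $X$. Let $\Gamma$ also act on $\Hyp^3$ as a geometrically finite Kleinian group, so that every element parabolic on $\Hyp^3$ is parabolic on $X$. Then the Cannon-Thurston map exists.}

\smallskip
When $X/\Gamma$ is non-compact, Thurston's hyperbolization theorem supplies such a Kleinian action. For surface groups we obtain the main theorem of \cite{Mj1} in variable curvature, with accidental parabolics permitted.

\smallskip
\noindent{\bf Theorem \ref{surface}:} {\it Let $S^h$ be a complete hyperbolic surface of finite area and $M=X/\Gamma$ a complete 3-manifold of pinched negative curvature. Let $i:S^h\to M$ be a homotopy equivalence sending a neighborhood of each puncture properly into a cusp. Then the lift $\til i:\Hyp^2\to X$ extends continuously to the compactifications.}

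\smallskip
\noindent{\bf Theorem \ref{lc}:} {\it If the limit set of a finitely generated torsion-free discrete group of isometries of a pinched Hadamard 3-manifold is connected, then it is locally connected.}

\smallskip
\noindent{\bf Relationship with Model Manifolds:}\\
The arguments of \cite{Mj1,Mj2} rest on the biLipschitz models built for the Ending Lamination Theorem \cite{Mi2,BCM} (see \cite{Bo5} for compressible ends). Those are theorems about constant curvature. We use neither these models nor hierarchies nor the hyperbolicity of the curve graph, so the proof is new for $\Hyp^3$ as well. The deep results that we do quote are tameness and hyperbolization, stated in Section \ref{sec-ends}. We do not address the point preimages of the map, which \cite{Mj2} describes in constant curvature.

\smallskip
\noindent{\bf History:}\\
Before \cite{Mj1}, Cannon-Thurston maps for Kleinian groups had been obtained, among others,
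\begin{enumerate}
\item by Floyd \cite{Fl} in the geometrically finite case;
\item by Cannon and Thurston \cite{CT} for fibers of closed 3-manifolds;
\item by Minsky \cite{Mi1}, Klarreich \cite{Kl} and Bowditch \cite{Bo2} under bounded geometry hypotheses;
\item by McMullen \cite{Mc} for punctured torus groups.
\end{enumerate}

Several ideas below are borrowed. Control of the convex hulls of subsurface groups is the `graph quasiconvexity' of \cite{Mj1}, proved there by drilling. We prove it by wrapping surfaces around closed geodesics, in the spirit of \cite{CG,So,Bo3}. The use of branched covers goes back to Gromov and Thurston \cite{GT} and Canary \cite{Ca1}, and to Hou in variable curvature (see \cite{Ag}). Proposition \ref{path} is a weak form of the comparison between electric distance and curve graph distance known for hyperbolic manifolds (see \cite{BB}). Sweepouts and Lemma \ref{cover} come from the covering theorem of Thurston and Canary \cite{Ca2}. Separating the universal cover by surfaces flowed out of the ends appears in \cite{CT}, in work of Miyachi and Souto on handlebodies (see \cite{Mj2}), and in Frankel's work on quasigeodesic flows \cite{Fr}.

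\subsection{Broad Scheme of Proof}
Suppose for the moment that $M=X/\Gamma=S\times\R$, with $S$ closed and both ends degenerate.

\subsubsection{Heights:} The height of a point in an end is its distance from the base surface, travel in Margulis tubes being free. If the geodesic representing a simple curve $\beta$ is high, then so is the convex hull of each component group of $S\setminus\beta$.

\subsubsection{Counting:} Every surface of bounded area has a curve of bounded length near a fixed efficient ray. Only $O(t)$ such curves occur below height $t$. This gives a path $\beta_0,\beta_1,\dots$ in the curve graph with only $O(t)$ terms below height $t$.

\subsubsection{Flows:} A point of $\til S$ lies in a complementary region of the lifts of each $\beta_n$. The convex hulls attached to these regions form a chain whose visual diameters are summable. Following the chains, we homotope $S$ out of the end along tracks with uniformly small tails.

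\subsubsection{Walls:} Flowing a closed curve out of both ends gives an annulus. Its distant lifts are visually small. Since $X$ is three dimensional they separate, and so everything behind them is small too.

\subsubsection{Outline of the paper:} Section 2 collects preliminaries. Sections 3 to 5 carry out the first two steps for an end that carries the fundamental group. Section 6 constructs flows for arbitrary ends. Section 7 proves Theorem \ref{main}, and Section 8 deduces the other two theorems.

\subsubsection{Notation:} Our theorems are trivial for elementary groups and are unaffected by passing to a subgroup of finite index. So we assume that $\Gamma$ is non-elementary, that $M=X/\Gamma$ is orientable, and that the curvature lies in $[-b^2,-1]$. Geodesic triangles in $X$ are then $1$-slim. We write $CH(H)$ for the convex hull of the limit set of $H<\Gamma$. All intersection numbers are taken mod $2$.

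\section{Pinched 3-Manifolds}

\subsection{Thin Parts}
A general reference is \cite{Bo1}. We use two standard facts.

\smallskip
\noindent (F1) Given $R,\eta>0$ there is $\eta'>0$ such that, if $g\ne1$ moves $x$ less than $\eta'$, then each $y\in B(x,R)$ is moved less than $\eta$ by a non-trivial power of $g$. Indeed, many successive translates $g^ky$ stay in $B(x,R+1)$, and the lower curvature bound limits the size of an $\eta$-separated subset of this ball.

\smallskip
\noindent (F2) Suppose $d(x,gx)\le L$. If $x$ is moved a distance $s\ge L$ straight towards the axis or the parabolic fixed point of $g$, without passing the axis, then its displacement under $g$ becomes at most $L/\cosh(s-L)$. This is the contraction of nearest point projection onto a convex set.

\smallskip
Fix $\ep<1$, below the Margulis constant and so small that the components of the $\ep$-thin part of $M$ are at distance at least $1$ from each other. The compact components are \emph{tubes}. The interiors of the others are \emph{cusps}. Let $Q$ be the union of the cusps, let $M_0=M\setminus Q$, and let $X_0\subset X$ be the preimage of $M_0$.

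The closure of a cusp is foliated by \emph{vertical rays}, which run from its boundary to the parabolic point. Collapsing these gives a retraction $\pi:M\to M_0$. The \emph{depth} $\dep(z)$ is the length of the vertical segment from $\pi(z)$ to $z$.

\begin{lemma}\label{cusp}
For each $R$ there is $R'=R'(R,b,\ep)$ such that the following hold.
\begin{enumerate}
\item Points within $R$ of $M_0$ have depth less than $R'$.
\item Two points of $M_0$ at distance at most $R$ are joined in $M_0$ by a path of diameter at most $R'$.
\item If a point $y$ of a geodesic $\gamma\subset X$ is within $R$ of $X_0$, then $y$ is within $R'$ of $\gamma\cap X_0$ or of an endpoint of $\gamma$.
\item If $H<\Gamma$ is non-elementary and $z\in X_0$ is within $R$ of $CH(H)$, then $z$ is within $R'$ of a point of $X_0$ on the axis of an element of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from (F1) and (F2). For (2), apply $\pi$ to a shortest path. If (3) fails, $y$ is the midpoint of a long segment inside a lifted cusp. Then $y$ is within $1$ of a point far along the vertical ray from one end of this segment, contradicting (1). For (4), $CH(H)$ lies in a uniform neighborhood of the union of the geodesics joining limit points of $H$ \cite{Bo1}. These geodesics are limits of axes, so (3) applies.
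\end{proof}

\subsection{Shrinking Families}
Identify $X\cup\partial X$ with the closed Euclidean unit ball centered at $o$, and write $|x-y|$ for Euclidean distance. A sequence of sets \emph{escapes} if each compact subset of $X$ meets only finitely many terms. If geodesic segments $[x_n,y_n]$ escape, then $|x_n-y_n|\to0$.

\begin{defn}
{\rm A family of subsets of $X$ is {\bf shrinking} if the Euclidean diameters of any escaping sequence of its members tend to $0$.}
\end{defn}

Sets of uniformly bounded diameter form a shrinking family, and so do geodesic rays. Vertical rays with escaping initial points escape, by Lemma \ref{cusp}(1). Two vertical rays in one lifted cusp have the same endpoint, so the subsets of individual closed lifted cusps form a shrinking family too. Concatenating boundedly many paths from shrinking families gives a shrinking family.

\subsection{Ends and Geometrical Finiteness}\label{sec-ends}
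We use tameness in its form relative to the cusps. It is due to Bonahon, Agol, and Calegari and Gabai \cite{Bon,Ag,CG} in constant curvature. In pinched curvature it is due to Agol \cite{Ag} when the cusps are hyperbolic and to Bowditch \cite{Bo3} in general.

\begin{theorem}\label{tame}
There is a compact core $K\subset M_0$, containing any prescribed compact subset of $M_0$, with the following properties. The set $P=K\cap\partial M_0$ consists of the tori of $\partial M_0$ and a core annulus of each other component. The closures of the components of $M_0\setminus K$ are finitely many products $E=S\times[0,\infty)$, where $S$ is compact, $\chi(S)<0$, $E\cap K=S\times\{0\}$ and $E\cap\partial M_0=\partial S\times[0,\infty)$.
\end{theorem}

We call $E$ an \emph{end} and $S$ its \emph{end surface}. The end is \emph{degenerate} if the union of the closed geodesics of $M$ meets it in an unbounded set. The group is \emph{geometrically finite} if the convex core meets $M_0$ in a compact set; elementary groups also count as geometrically finite. Parts (2) and (4) of Lemma \ref{cusp} give the following at once.

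\begin{lemma}\label{finite}
If $E$ is not degenerate, each bounded neighborhood of the convex core meets $E$ in a bounded set. If no end is degenerate, $\Gamma$ is geometrically finite.
\end{lemma}

We also quote the following results.

\smallskip
\noindent (G1) Two geometrically finite actions of a group on pinched Hadamard manifolds, with the same parabolics, have equivariantly homeomorphic limit sets \cite{Bo4}. By the convergence property, this homeomorphism extends the map of orbits continuously.

\smallskip
\noindent (G2) Theorem \ref{main} holds if $X=\Hyp^3$ and both actions are geometrically finite \cite{Fl,MS}.

\smallskip
\noindent (G3) If $M_0$ is non-compact, $\Gamma$ has a geometrically finite action on $\Hyp^3$ whose quotient has relative core $(K,P)$. In particular the parabolics are the same. This action has infinite covolume, so every finitely generated subgroup is geometrically finite on $\Hyp^3$. Both statements are Thurston's; see \cite{Mo}. We call this action the \emph{reference action}.

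\begin{lemma}\label{genus}
After passing to a subgroup of finite index, every end surface has genus at least $2$.
\end{lemma}

\begin{proof}
If there is an end, $\Gamma$ is residually finite by (G3). Take a finite quotient in which every boundary curve of every end surface has large order, and apply the Riemann-Hurwitz formula.
\end{proof}

\subsection{Branched Covers}

\begin{lemma}\label{branch}
Let $N=X/H$ with $H<\Gamma$ non-elementary, and take finitely many primitive closed geodesics in $N$. After adding at most one more, we can perturb them arbitrarily little to an embedded link $\Delta$, still containing any prescribed finite set of their points, with the following property. There is a double cover $q:\widehat N\to N$, branched along $\Delta$ and trivial outside a compact set, with a complete smooth pinched metric of curvature at most $-1/2$, such that $q$ is $3$-Lipschitz and is a local isometry outside a compact set.
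\end{lemma}

\begin{proof}
Each non-zero class in $H_1(N;\Z_2)$ contains infinitely many primitive closed geodesics. So by adding one we can make the sum of the geodesics null-homologous.

The geodesics have finitely many crossings. At each one, keep one strand and move the others slightly, keeping them geodesic near the crossing. The resulting link $\Delta$ has small geodesic curvature, supported away from the crossings. A $C^2$-small conformal change of metric, with prescribed gradient along $\Delta$, makes it geodesic. Call the new metric $g$.

In Fermi coordinates $(\rho,\theta,s)$ about $\Delta$ let
$g_1=d\rho^2+\sinh^2\!\rho\,d\theta^2+\cosh^2\!\rho\,ds^2$. This has the same $1$-jet as $g$ along $\Delta$. Replace $g$ by $g+\chi(\rho)(g_1-g)$, where the cutoff $\chi$ equals $1$ near $0$, has small support, and has $|\rho\chi'|+|\rho^2\chi''|$ small. The new curvature tensor is arbitrarily close to a convex combination of those of $g$ and $g_1$. So the curvature is at most $-1/2$, and the metric is $g_1$ for $\rho\le\rho_0$, say.

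A compact spanning surface for $\Delta$ defines the double cover. Near the branch locus the lifted metric is
$d\rho^2+k^2\sinh^2\!\rho\,d\theta^2+\cosh^2\!\rho\,ds^2$ with $k=2$. We smooth it by making $k(\rho)$ increase from $1$ near $0$ to $2$ near $\rho_0$. With $w=k'\sinh^2\!\rho$, the principal sectional curvatures are
$$-1,\qquad -1-\frac{k'}{k}\tanh\rho,\qquad -1-\frac{w'}{k\sinh^2\!\rho}.$$
Let $w$ rise from $0$ to a small constant, and return to $0$ inside $(\rho_0/2,\rho_0)$ with $w'\ge-\frac12\sinh^2\!\rho$. Placing the rise suitably near $0$ makes $\int w/\sinh^2\!\rho=1$, as required. Since $k\ge1$, the map $q$ is $3$-Lipschitz.
\end{proof}

\section{Heights and Surfaces of Bounded Area}\label{sec-height}
Call an end $E=S\times[0,\infty)$ \emph{full} if $S$ has genus at least $2$ and $S\to M$ is a homotopy equivalence. {\it From here through Section \ref{sec-full}, $E$ is a full end.}

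The cusps adjacent to $E$ are \emph{peripheral}; they correspond to the components of $\partial S$. Let $E^+$ be the union of $E$ and their closures. Since $K\cong S\times I$ \cite[Chapter 10]{He}, the complement of the peripheral cusps is a product $S\times\R$ extending $E$. Continuing along vertical rays, we write $M=S^\circ\times\R$, where $S^\circ$ is $S$ with punctured disks attached.

A \emph{curve} is an isotopy class of essential non-peripheral simple closed curves on $S$. The letter $D$ stands for a constant depending only on $b,\ep,S$ and any indicated arguments. It may increase from line to line.

\subsection{The Height Function}
A \emph{chain} is a sequence of points of $M_0$ in which consecutive points are at distance at most $1$ or lie in a common tube. The \emph{height} $h(z)$ of $z\in M_0$ is the least number of steps in a chain from $M_0\setminus(S\times(0,\infty))$ to $z$. Extend $h$ to $M$ by $h=h\circ\pi$, and lift it to all covers. The set $M_0\cap\{h=0\}$ is connected and non-compact, and contains the frontier of $E^+$.

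The \emph{electric distance} between two points of $M$ is the infimum, over paths joining them, of the length spent outside tubes.

\begin{lemma}\label{lip}
If $z,z'$ have depth at most $R$ and electric distance at most $R$, then $|h(z)-h(z')|\le D(R)$. Also, $h(z)\to\infty$ as $z\to\infty$ in $E$.
\end{lemma}

\begin{proof}
We may assume $z,z'\in M_0$. As tubes are $1$-separated, we may further assume that $d(z,z')$ is bounded. By Lemma \ref{cusp}(2), the two points lie in a connected subset of $M_0$ of bounded diameter. In a shortest chain of steps of length at most $1$ within this subset, alternate points are $1$-separated. Hence the chain has boundedly many steps.

For the same reason, points of $E$ of bounded height are at bounded electric distance from $S\times\{0\}$. Since tubes are compact and $1$-separated, such points form a bounded set.
\end{proof}

For a loxodromic conjugacy class $c$ with closed geodesic $c^*$, let $h(c)$ be the minimum of $h$ on $c^*\cap M_0$. For parabolic $c$ put $h(c)=0$.

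\begin{lemma}\label{loop}
If a curve $c$ is represented by a loop of length at most $L$ at $z\in M_0$, then $|h(c)-h(z)|\le D(L)$.
\end{lemma}

\begin{proof}
By (F2), within bounded distance of $z$ we reach $c^*$, or the tube of $c$, or the cusp of $c$. In the last case the cusp is not peripheral, so $h=0$ on its boundary. Apply Lemma \ref{lip}.
\end{proof}

A \emph{crossing line} is a proper line in $M_0$ with one half eventually in $E$ and the other eventually outside $E$.

\begin{lemma}\label{line}
There is a crossing line $r_0$ such that, for all $L$ and $t$, at most $D(L)(t+1)$ curves are represented by loops of length at most $L$ at points of $r_0$ with $0<h\le t$.
\end{lemma}

\begin{proof}
At most $D(R)$ curves have a loop of length at most $R$ at a given point. Indeed, if the point is very thin, (F1) puts all these loops in one tube or cusp, whose fundamental group is cyclic. Otherwise a packing bound applies.

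Take shortest chains to points of larger and larger height, and pass to a diagonal limit. This gives a chain $z_0,z_1,\dots$ with $n-1\le h(z_n)\le n$. If $z_n,z_{n+1}$ lie in a common tube, join them by going radially to the core, along it, and radially out. Otherwise join them by Lemma \ref{cusp}(2). Complete this ray to $r_0$ by a proper ray in $\{h=0\}$.

On the $n$-th piece, $|h-n|\le D$. By (F1) and (F2), a point of this piece is either within $D(L)$ of $\{z_n,z_{n+1}\}$, or so far inside the tube that its loops of length $L$ stay in the tube. So each piece contributes at most $D(L)$ curves.
\end{proof}

\subsection{Cutting and Capping}
A map of a triangulated surface is \emph{straight} if edges go to geodesics and each triangle is coned geodesically from a vertex. In curvature at most $-a$, a straight triangle has area at most $\pi/a$. Our triangulations have one interior vertex and one vertex on each boundary component. A piecewise smooth map of area less than $A$ is $1$-Lipschitz for some smooth metric of area at most $A$.

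Fix $A=10^4|\chi(S)|$, which exceeds all the areas below, and put $W=1000A/\ep$. By Lemma \ref{cusp}(1) choose $d_0<d_1$ so that
\begin{itemize}
\item points within $W+2$ of $M_0$ have depth less than $d_0$;
\item points of depth at least $d_1$ are at electric distance more than $W+2$ from points of depth at most $d_0$.
\end{itemize}

\begin{defn}
{\rm An {\bf $A$-surface} is a $1$-Lipschitz map $f:F\to M$ from a compact connected orientable Riemannian surface with $\chi(F)<0$ and area at most $A$. Each boundary component must go to an essential loop of length less than $\ep/100$, at depth at least $d_1$ in a peripheral cusp. The surface is {\bf marked} if $F=S$ and $f$ is homotopic to the inclusion.}
\end{defn}

A marked surface is a relative cycle in $(M,Q)$ that has odd intersection number with every crossing line.

\begin{lemma}\label{coarea}
Let $v$ be a $1$-Lipschitz function on the domain $F$ of an $A$-surface, and let $J$ be an open interval of length $W$ missing $v(\partial F)$. Then there are finitely many disjoint circles in $\Int F$, of total length less than $\ep/100$, on which $v$ takes values in $J$ and avoids any prescribed finite set, such that on each complementary piece either $v>\inf J$ or $v<\sup J$.
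\end{lemma}

\begin{proof}
Approximate $v$ closely by a smooth $2$-Lipschitz function. Sard's theorem and the coarea formula give a suitable regular level.
\end{proof}

Call a circle \emph{inessential} if it bounds a disk or is parallel to a component of $\partial F$. If all the circles are inessential, there is a unique piece, the \emph{body}, whose complement consists of disks and boundary annuli. We then \emph{cap} $f$. On each of these disks we replace $f$ by the geodesic cone from a point of the boundary circle. On each annulus we straighten the transverse arcs. The capped map $f'$ is homotopic to $f$ relative to the body and $\partial F$. Its disks lie within $\ep/10$ of the body. By convexity of distance, its annuli consist of essential loops shorter than $\ep/10$, so they lie in $Q$.

For $t\ge0$ put
$$U_t=\{h>t\}\cap\{\dep<d_1\},\qquad V_t=\{h\le t\}\cup\{\dep>d_0\}.$$
A vertical ray that starts in $V_t$ stays in $V_t$.

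\begin{lemma}\label{cut}
{\rm(Cutting at height $t$.)} On every $A$-surface there are disjoint circles, of total length less than $\ep/100$, with the following properties.
\begin{enumerate}
\item The image of each circle is null-homotopic or lies in a peripheral cusp, and its $1$-neighborhood lies in $V_{t+D}$.
\item Each piece maps into $U_t$, or else the $1$-neighborhood of its image lies in $V_{t+D}$.
\item Suppose that all the circles are inessential. If the body maps into $U_t$, then $h>t-D$ on $f'(F)\cap M_0$. Otherwise $h\le t+D$ on $f'(F)\cap M_0$.
\end{enumerate}
On a marked surface all the circles are inessential.
\end{lemma}

\begin{proof}
Let $u$ be the electric distance from $M\setminus U_t$. It is constant on each tube. Apply Lemma \ref{coarea} to $u\circ f$ with $J=(0,W)$, avoiding the values of $u$ on the tubes that meet $f(F)$. The circles miss the tubes. They lie in $U_t$, so they miss the non-peripheral cusps too. By Lemma \ref{lip} and the choice of $d_1$, we have $\{u\le W+1\}\subset V_{t+D}$. All the statements follow.
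\end{proof}

\begin{lemma}\label{near}
There is $L=L(A,\ep)$ with the following property. For every crossing line $r$ and marked $A$-surface $f$, some curve has a simple representative $c\subset S$ such that $f(c)$ has length at most $L/3$ and comes within $L/3$ of $r$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{coarea} to $d(f(\cdot),r)$ with $J=(1,W+1)$. We are done unless all the circles are inessential. In that case the capped surface meets $r$. Its disks and annuli miss $r$, so the body meets $r$ and hence lies within $W+1$ of it.

Close up the body with round hemispheres. The result has positive genus and area at most $A+1$. So its shortest non-contractible loop has length at most $\sqrt{2(A+1)}$ \cite{Heb}. This loop is simple and can be taken in the body.
\end{proof}

\begin{lemma}\label{simple}
There is $D$ such that for every curve $\beta$ with $h(\beta)\ge D$:
\begin{enumerate}
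\item the $1$-neighborhood of $\beta^*$ misses $V_{h(\beta)-D}$;
\item some proper ray in $M_0$ starts on $\beta^*$ and misses $V_{h(\beta)-D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a straight marked $A$-surface $f$ in which $\beta$ is an edge mapping to $\beta^*$.

(1) Let $u$ be the distance from the complement of the peripheral cusps. Apply Lemma \ref{coarea} to $u\circ f$ with $J=(0,W)$. The circles lie in peripheral cusps, so they are inessential. The body has non-abelian image in $\pi_1M$, so $u<W$ on it.

Suppose that $u>W+1$ at a point of $\beta^*$. This point lies on an arc of $\beta$ in a complementary disk or annulus of the body, with both endpoints on the frontier circle. The arc is simple, so it is homotopic into that circle and goes round it at most once. Its image is geodesic and therefore has length less than $\ep$, which is absurd.

As $h(\beta)>0$, the geodesic $\beta^*$ misses the other cusps. So it stays within $W+1$ of $M_0$. Now apply Lemmas \ref{cusp}(3) and \ref{lip}.

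(2) Cut $f$ at a height $t=h(\beta)-D$, with $D$ so large that $\beta^*$ misses the set $V$ appearing in Lemma \ref{cut}. Then $\beta$ lies in the body, and the body maps into $U_t$. The capped surface meets $r_0$, in the body or in a disk. Join $\beta^*\cap M_0$ to this point through the body, apply $\pi$ to the path, and continue along $r_0$ out of $E$. Along this ray $h>t-D$.
\end{proof}

\section{Convex Hulls of Subsurface Groups}

\subsection{Wrapping}\label{sec-wrap}
Let $Y$ be either $S$ or a component of $S$ cut along a curve $\beta$. Put $H=\pi_1Y$. Then $N=X/H=Y^\circ\times\R$, where the cover $Y^\circ$ of $S^\circ$ is $Y$ with punctured disks attached along $Y\cap\partial S$ and with funnels attached along the copies of $\beta$.

Given finitely many closed geodesics in $N$, take $\Delta$ and $q:\widehat N\to N$ from Lemma \ref{branch}. Cut off the funnels far out to get $Y'\subset Y^\circ$. Choose $Y'$ and $T$ so large that $q$ is trivial outside a compact subset of the interior of the \emph{box} $Y'\times[-T,T]$. If $Y\ne S$, let $F$ be the boundary of the box. If $Y=S$, let $F$ be its upper boundary component. In either case truncate $F$ very deep in the cusps.

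Lift $F$ to $\widehat N$, straighten it there, and project it back by $q$. The boundary stays in the cusps throughout. Composing with $N\to M$ gives an $A$-surface, the \emph{wrapped surface} $f$. We cap a wrapped surface in $\widehat N$ and then project. Since $q$ is $3$-Lipschitz, the properties of the caps and Lemma \ref{cut}(3) are unchanged.

\begin{lemma}\label{enclose}
Let $\varrho$ be a proper ray in $N$ that starts on $\Delta$ and lies over $M_0$. If $Y=S$, assume that it exits $E$. Then every capping of the wrapped surface meets $\varrho$.
\end{lemma}

\begin{proof}
The ray crosses $F$ an odd number of times. A lift of $\varrho$ and its image under the deck involution form a proper line in $\widehat N$, which has odd intersection number with the lift of $F$. This number is unchanged by homotopies that keep the boundary over $Q$.
\end{proof}

\begin{prop}\label{exit}
If $E$ is degenerate and $r$ is a crossing line, then there are curves represented by loops of length at most $L$ at points of $r$ of arbitrarily large height.
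\end{prop}

\begin{proof}
Given $t$, choose a point $(x,s)\in E$ on a closed geodesic, with $s$ so large that $h>t+D$ on $\{x\}\times[s,\infty)$. Wrap this geodesic with $Y=S$, and cut at height $t$. By Lemmas \ref{enclose} and \ref{cut}(3), the body maps into $U_t$. The curve given by Lemma \ref{near} meets the body. By Lemma \ref{lip}, the nearby point of $r$ has height at least $t-D$.
\end{proof}

\subsection{A Parity Criterion}
Now let $Y\ne S$. Realize $H$ as a Fuchsian group uniformizing $Y^\circ$, with punctures parabolic and funnels hyperbolic. Let $\Lambda_H\subset S^1$ and $\Omega_H\subset S^2$ be its limit set and domain of discontinuity. Then $\Int F$ is the double $\Omega_H/H$, and its preimage in $X$ is a copy of $\Omega_H$. The \emph{gaps}, that is, the components of $S^1\setminus\Lambda_H$, are the lifts of the circles $F\cap(Y^\circ\times\{0\})$.

\begin{lemma}\label{parity}
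Let $c\subset F$ be an embedded circle whose class in this Fuchsian group is trivial or parabolic. If a lift $\til c\subset\Omega_H$ crosses every gap an even number of times, then $c$ is inessential.
\end{lemma}

\begin{proof}
The closure of $\til c$ is a Jordan curve. It meets $\Lambda_H$ in at most one point, a parabolic fixed point $p$. Label each point of $\Lambda_H\setminus\{p\}$ by the side of the Jordan curve on which it lies. The two endpoints of a gap get the same label, which we give to the whole gap. The label is now locally constant on the connected set $S^1\setminus\{p\}$, and so it is constant. Hence one side of the Jordan curve lies in $\Omega_H$.

In the trivial case this makes $c$ null-homotopic in $F$. In the parabolic case that side is invariant under the parabolic and contains a horodisk at $p$, so $c$ is homotopic into a puncture.
\end{proof}

\subsection{Heights of Hulls}

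\begin{prop}\label{hull}
Let $\beta$ be a curve and $Y$ a component of $S$ cut along $\beta$. Every $z\in X_0$ within $R$ of $CH(\pi_1Y)$ satisfies $h(z)\ge h(\beta)-D(R)$.
\end{prop}

\begin{proof}
By Lemmas \ref{cusp}(4) and \ref{lip}, it suffices to treat a point $z$ over $M_0$ on a primitive closed geodesic $\gamma\subset N$. Suppose that $h(\beta)-h(z)$ is larger than a large multiple of the constants above, and let $t$ be the average of $h(\beta)$ and $h(z)$.

Let $\Delta_0\subset N$ consist of the one or two closed geodesics that represent the copies of $\beta$ in $\partial Y$. They lie over $\beta^*$. Lemma \ref{simple}(2) gives a \emph{high ray} starting on $\Delta_0$, along which $h\ge h(\beta)-D$. There is also a \emph{low ray} from $z$, along which $h\le h(z)+D$: follow a shortest chain down to $\{h=0\}$, and go to infinity there. Both rays are proper and lie over $M_0$.

Wrap $\Delta_0\cup\gamma$, keeping the initial points of both rays on the link, and cut the wrapped surface $f$ at height $t$. We claim that every cutting circle $c$ is inessential. Granting this, Lemma \ref{cut}(3) shows that the capped surface misses one of the two rays, contradicting Lemma \ref{enclose}.

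To prove the claim, attach a proper half-infinite annulus to each component of $\Delta_0$. It consists of a homotopy to the corresponding component of $\partial Y\times\{0\}$, followed by the funnel at level $0$. We take the box to contain these homotopies in its interior. The lifts of the annuli to $X$ are half-planes $A_I$, one for each gap $I$. The half-plane $A_I$ meets the preimage of $F$ exactly in $I$, and its boundary is a lift $l_I$ of a component of $\Delta_0$.

By Lemma \ref{cut}(1), the class $g\in H$ of $c$ is trivial or is conjugate to a power of a component of $Y\cap\partial S$. A loop in $N\setminus\Delta_0$ in this class lifts to a closed curve or a $g$-invariant line. Since $\langle g\rangle$ meets the stabilizer of $l_I$ trivially, this lift meets $A_I$ in a compact set. The same is true of the lift of any homotopy of the loop. So the intersection number with $A_I$ is defined, and under a homotopy it changes by the intersection number of the lifted homotopy with $l_I$.

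For $c\subset F$ this number is the parity of the crossings of $\til c$ with $I$. We follow it through two homotopies.

First homotope $c$ to $f(c)$. This homotopy factors through $\widehat N$. Each transverse intersection with the branch locus projects to an intersection of local degree $\pm2$, so the parity is unchanged.

Next, if $g=1$, contract $f(c)$ within its $1$-neighborhood. If $g\ne1$, push $f(c)$ far up the vertical rays, into a punctured disk of $Y^\circ$ times $\R$. These homotopies lie over $V_{t+D}$, and so miss $\Delta_0$ by Lemma \ref{simple}(1). At the end the intersection number with $A_I$ is zero.

Thus $\til c$ crosses every gap an even number of times, and Lemma \ref{parity} proves the claim.
\end{proof}

\begin{cor}\label{adjacent}
If $\beta,\beta'$ are disjoint curves, then $|h(\beta)-h(\beta')|\le D$.
\end{cor}

\begin{proof}
Let $Y$ be a component of $S$ cut along $\beta$ that contains $\beta'$. If $\beta'$ is loxodromic, its axis lies in $CH(\pi_1Y)$. If it is parabolic, this hull contains a line that enters a lifted non-peripheral cusp, and hence a point of $X_0$ of height $0$. Either way $h(\beta')\ge h(\beta)-D$. Now exchange $\beta$ and $\beta'$.
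\end{proof}

\section{Constructing a Path of Curves}

\begin{lemma}\label{inter}
There are $\eta>0$ and $I_0$ with the following property. Let $f,f_1$ be marked surfaces whose equivariant lifts are within $\eta$ of each other. Let $c,c_1\subset S$ be simple representatives of curves such that $f(c)$ and $f_1(c_1)$ have length at most $L$. Then the geometric intersection number of the two curves is at most $I_0$.
\end{lemma}

\begin{proof}
By (F1), choose $\eta<1$ so that the $(2L+1)$-ball about any $5\eta$-thin point lies in one tube or cusp. Assume that $c$ meets $c_1$. If $f(c)$ contains a $5\eta$-thin point, both curves are conjugate into one cyclic group, and so they are equal.

Otherwise, cut $c$ and $c_1$ into at most $L/\eta+1$ arcs each, with images of length at most $\eta$. In $\til S$, a lifted arc of $c$ meets at most one lift of a given arc of $c_1$. For if it met two, a non-trivial element would move a point over $f(c)$ by at most $4\eta$. So at most $(L/\eta+1)^2$ orbits of pairs of lifts of $c$ and $c_1$ intersect.
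\end{proof}

Let $\mathcal B$ be the graph whose vertices are the curves represented by loops of length at most $L$ at points of $r_0$. Join two vertices if their intersection number is at most $I_0$.

\begin{lemma}\label{conn}
The graph $\mathcal B$ is connected.
\end{lemma}

\begin{proof}
Fix deep positions in the cusps for the boundary vertices. Each vertex of $\mathcal B$ is an edge, with image of length at most $L$, of a straight marked $A$-surface: put the interior vertex at the base point of the loop.

Any two of these surfaces are joined by a continuous path of marked $A$-surfaces. Indeed, the image of the interior vertex can be moved continuously, and any two triangulations differ by flips and isotopy \cite{Ha}. It remains to connect two fillings of one geodesic triangle or quadrilateral in $X$. Contract a filling geodesically towards a point, adding the annulus swept out by its boundary. This joins it to the cone over its boundary, while increasing the area by at most $4\pi$.

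Subdivide the path finely, apply Lemma \ref{near} at each point of subdivision, and use Lemma \ref{inter}.
\end{proof}

\begin{prop}\label{path}
If $E$ is degenerate, there are loxodromic curves $\beta_0,\beta_1,\dots$, consecutive ones being distinct and disjoint, such that
$$\sum_n e^{-\kappa h(\beta_n)}<\infty\quad\text{for every }\kappa>0.$$
\end{prop}

\begin{proof}
The curve graph is connected. Up to homeomorphism there are finitely many pairs of curves with intersection number at most $I_0$. So the ends of an edge of $\mathcal B$ are at bounded distance in the curve graph. By Corollary \ref{adjacent}, their heights differ by at most $D$.

Fix $t_0$ larger than the constant of Lemma \ref{loop} and larger than the height of some vertex. By Lemmas \ref{loop} and \ref{line}, at most $D(t+1)$ vertices have height in $(t_0,t]$. Hence the subgraph spanned by the vertices of height greater than $t_0$ is locally finite. It is infinite by Proposition \ref{exit}. By Lemma \ref{conn}, each of its components contains a vertex of height at most $t_0+D$, so it has finitely many components.

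By K\"onig's lemma the subgraph contains an infinite path without repetitions, and the linear bound makes the sums along this path converge. Replace each edge by a path of bounded length in the curve graph. By Corollary \ref{adjacent} the sums still converge. Finally, discard an initial segment so that all heights are positive.
\end{proof}

\section{Flows}

\subsection{Full Degenerate Ends}\label{sec-full}
The \emph{tracks} of a map $\Phi:S\times[0,\infty)\to M$ are the lifts to $X$ of the paths $\Phi(x,\cdot)$.

\begin{prop}\label{fullflow}
Let $E$ be full and degenerate. There is a proper map $\Phi:S\times[0,\infty)\to E^+$, starting at the inclusion of $S\times\{0\}$ and keeping $\partial S$ in $\overline Q$, with the following properties.
\begin{enumerate}
\item For every compact $B\subset M$ there is $T$ such that each geodesic joining two points of a track beyond time $T$ projects into $E^+\setminus B$.
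\item Beyond some time, each point of the image is joined to a closed geodesic in $E^+$ by a path in $E^+$ of uniformly bounded length.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf Step 1: Construction.} Realize the curves $\beta_n$ as geodesics of a hyperbolic metric on $S$. The lifts of $\beta_n$ cut $\til S$ into closed \emph{$n$-regions}. For each region $Z$ let $C(Z)\subset X$ be the convex hull of the limit set of its stabilizer.

Choose an equivariant map $f_n:\til S\to X$ that sends the lifts of $\beta_n$ to their axes and sends $\partial S$ to very short loops in the cusps, with $f_n(Z)\subset C(Z)$ for every $n$-region $Z$. This can be done cell by cell, because the hulls are convex and contain rays to the relevant parabolic points. For $n\le t\le n+1$, let $\Phi$ be the geodesic homotopy from $f_n$ to $f_{n+1}$. It keeps the boundary loops short, and so keeps them in $Q$.

Suppose that $x$ lies in the $n$-region $Z$ and the $(n+1)$-region $Z'$. As $\beta_n$ and $\beta_{n+1}$ are disjoint, $Z\cap Z'$ contains a whole lift of one of them. The corresponding axis lies in $C(Z)\cap C(Z')$. So $[f_n(x),f_{n+1}(x)]$ lies within $1$ of $C(Z)\cup C(Z')$. Proposition \ref{hull} and Corollary \ref{adjacent} now give
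\begin{equation}\label{high}
h(z)\ge h(\beta_n)-D(R)\quad\text{for all }z\in X_0\text{ within }R\text{ of }[f_n(x),f_{n+1}(x)].
\end{equation}

It follows that $\Phi$ is proper. For large $n$, the connected set $\Phi(S\times[n,\infty))$ contains $\beta_n^*$ and misses the frontier of $E^+$, so it lies in $E^+$. Each point of a hull is at bounded distance from an axis in that hull, so (2) follows from Proposition \ref{hull} in the same way. Since $E^+\to M$ is a homotopy equivalence, we can replace an initial part of $\Phi$ by a homotopy in $E^+$ that starts at the inclusion and keeps $\partial S$ in $\overline Q$.

\smallskip
\noindent{\bf Step 2: Summation.} Let $s=R'+1$, where $R'$ is given by Lemma \ref{cusp} for $R=1$. For $x,y\in X$ define
$$m(x,y)=\inf\{h(z): z\in X_0,\ \text{and } z\in[x,y]\text{ or }d(z,\{x,y\})\le s\}\in[0,\infty].$$
There is a constant $D_0>0$ such that
$$m(x,y)\ge\min\{m(x,w),m(w,y)\}-D_0\quad\text{for all }x,y,w.$$
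Indeed, a point $z\in[x,y]\cap X_0$ is within $1$ of another side of the triangle. By Lemma \ref{cusp}(3), it is within $s$ of an endpoint of that side or of a point of $X_0$ on that side. In the second case use Lemma \ref{lip}.

Put $\delta=2^{-m/2D_0}$. Then $\delta(x_0,x_3)\le2\max_{i<3}\delta(x_i,x_{i+1})$ for any four points. Frink's inequality follows:
\begin{equation}\label{frink}
\delta(x_0,x_k)\le2\sum_{i<k}\delta(x_i,x_{i+1})\qquad(k\ge1).
\end{equation}
To see this, choose a step such that the sums before and after it are each at most half of the total, and use induction on $k$. Empty parts do no harm, as $\delta(x,x)\le\delta(x,y)$.

Let $x,y$ lie on one track beyond time $n$. By \eqref{high} and \eqref{frink},
$$\delta(x,y)\le2\sum_{k\ge n}2^{-(h(\beta_k)-D)/2D_0}.$$
This tends to $0$ by Proposition \ref{path}. Thus $m(x,y)\to\infty$ uniformly as $n\to\infty$.

In particular, for large $n$ the projection of $[x,y]$ misses the frontier of $E^+$ and so stays in $E^+$. Suppose that it meets $B$. By Lemma \ref{cusp}(3), either $x$, or $y$, or a point of $[x,y]\cap X_0$ projects within bounded distance of $B$. For large $n$ this contradicts the properness of $\Phi$ or the size of $m(x,y)$. This proves (1).
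\end{proof}

\subsection{General Ends}
We now drop the assumption that $E$ is full.

\begin{defn}
{\rm A {\bf flow} for an end $E=S\times[0,\infty)$ is a proper map $\Phi:S\times[0,\infty)\to M\setminus\Int K$ that starts at the inclusion of $S\times\{0\}$, keeps $\partial S$ in $\overline Q$, and whose tracks form a shrinking family.}
\end{defn}

\begin{theorem}\label{flow}
Suppose that all end surfaces have genus at least $2$. If $\ep$ is small enough and $K$ is large enough, then every end has a flow. For a degenerate end $E$ we have in addition:
\begin{enumerate}
\item the tracks converge uniformly, in the Euclidean metric, to points of $\Lambda$;
\item for every proper ray $r$ in $E$, there are loxodromic loops of bounded length based at a sequence of points of $r$ tending to infinity.
\end{enumerate}
\end{theorem}

\begin{proof}
{\bf Step 1: Non-degenerate ends.} Let $C\supset K$ be a closed metric neighborhood of the convex core. By Lemma \ref{finite}, some $S\times[T,\infty)$ misses $C$. For $y\notin C$ let $\nu_t(y)$ be the geodesic ray from $y$ that leads directly away from $C$.

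Let $\lambda:S\to S$ collapse a collar onto $\partial S$. Let $\tau:S\to[0,\infty]$ be continuous, zero off the collar, and infinite exactly on $\partial S$. The flow begins with a homotopy in $E$ from $(x,0)$ to $(\lambda(x),T)$. It continues with
$$(x,t)\mapsto\nu_{t-a}(\lambda(x),T+a),\qquad a=\min\{t,\tau(x)\}.$$
This is proper. Each track consists of a bounded path, a path on the boundary of a lifted cusp, and a geodesic ray; either of the last two may be absent. So the tracks form a shrinking family.

\smallskip
\noindent{\bf Step 2: Reduction to a full end.} Let $s_0=1,s_1,\dots,s_k$ generate $\Gamma$. Choose a loxodromic $a$ whose fixed points satisfy $s_ia^+\ne a^-$ for all $i$. For large $n$, the generators $g_i=s_ia^n$ and all the products $g_ig_j$ are loxodromic. Apply Lemma \ref{branch} to their closed geodesics, obtaining $q:\widehat M\to M$ branched along $\Delta$. After rescaling both manifolds, we may assume that $\widehat M$ has curvature at most $-1$. Take $\ep$ small enough for both, and take $K$ large, so that the compact set outside which $q$ is trivial and locally isometric is thick and lies in $\Int K$.

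Then $\widehat K=q^{-1}(K)$ has incompressible boundary. Otherwise the equivariant loop theorem \cite{MY} gives a compressing disk that is invariant under the deck involution or disjoint from its image. The involution preserves no boundary component, so the second case holds. The disk then projects to a compressing disk of $K$ that misses $\Delta$. This gives an action of $\Gamma$ on a tree, without global fixed point, in which all $g_i$ and $g_ig_j$ are elliptic. That contradicts Serre's lemma.

Let $M'$ be the cover of $\widehat M$ corresponding to a lift of $S$. It has a full end $E'$. The projection $j:E'^+\to M$ is proper and locally isometric. It maps $E'$ homeomorphically onto $E$ and maps each peripheral cusp homeomorphically onto a cusp.

If $E$ is degenerate, so is $E'$. Suppose not. Let $C'$ be a metric neighborhood of the convex core of $M'$ that contains $S\times\{0\}$. It also contains the vertical rays over $\partial S\times\{0\}$, and hence the whole frontier of $\pi^{-1}(E')$. A closed geodesic of $M$ either lies in $\pi^{-1}(E)$ or meets it in geodesic arcs that end on its frontier. In both cases the copies in $\pi^{-1}(E')$ lie in $C'$. But $C'\cap E'$ is bounded by Lemma \ref{finite}, so $E$ is not degenerate.

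\smallskip
\noindent{\bf Step 3: Degenerate ends.} Compose the map of Proposition \ref{fullflow} for $E'$ with $j$. A geodesic as in part (1) of that proposition is homotopic within $E'^+$ to the corresponding piece of track, and $j$ carries it to a geodesic. So in $M$, too, geodesics joining late points of a track avoid any given compact set.

Hence the tails of the tracks beyond time $T$ have Euclidean diameter tending to $0$ uniformly as $T\to\infty$. For fixed $T$, the initial pieces have uniformly bounded diameter in $X$. So the tracks form a shrinking family and converge uniformly. By Proposition \ref{fullflow}(2) they stay at bounded distance from $CH(\Gamma)$, so their limits lie in $\Lambda$.

For (2), extend the copy of $r$ in $E'$ to a crossing line and apply Proposition \ref{exit}. By Lemma \ref{loop}, the high loops so obtained are homotopic within $E'^+$ to closed geodesics. Their images in $M$ are therefore loxodromic.
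\end{proof}

\section{Cannon-Thurston Maps}
Until the proof of Theorem \ref{main}, assume that $M_0$ is non-compact and that all end surfaces have genus at least $2$. Fix $\ep$, $K$ and flows as in Theorem \ref{flow}, and fix a reference action.

\subsection{Splitting into Geometrically Finite Pieces}
Two curves on $\partial K$ that cross exactly once cannot both vanish in $H_1(K;\mathbb Q)$. So there is a homomorphism $\varphi:\Gamma\to\Z$ that is non-zero on the fundamental group of every end surface.

\begin{lemma}\label{cover}
Every finitely generated subgroup $H$ of $\ker\varphi$ is geometrically finite on $X$.
\end{lemma}

\begin{proof}
We may assume that $H$ is non-elementary. By Lemma \ref{genus} we may also assume that Theorem \ref{flow} applies to $N=X/H$, with a thinness constant at most $\ep$. Let $K_N\subset M_N\subset N$ be the preimages of $K$ and $M_0$. Then $M_N\subset N_0$. Suppose that $N$ has a degenerate end $E_N$.

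We first show that $K_N\cap E_N$ is compact. If not, it contains a proper ray, because $K_N$ is connected. Theorem \ref{flow}(2) then gives elements $g_n\in\Gamma$ in distinct cosets $Hg_n$, and loxodromic elements $c_n\in H$ that move $g_no$ a bounded distance. After passing to a subsequence, $g_n^{-1}c_ng_n=c$ is constant. Let $y\in\Hyp^3$ lie on the axis of $c$ in the reference action. The points $g_ny$ lie in the convex hull of $H$ in $\Hyp^3$, and their injectivity radii are bounded below. As $H$ is geometrically finite on $\Hyp^3$, they fall into finitely many $H$-orbits. This is a contradiction.

Shrink $E_N$ so that it misses $K_N$. A loxodromic loop cannot project into a cusp of $M$. So the bounded loops far out in $E_N$ contain points of $M_N$, and these points lie in $E_N$ by Lemma \ref{cusp}(2). Thus $E_N\cap M_N$ is non-compact.

Now $M_N$ is the union of $K_N$ and covers $\widehat S\times[0,\infty)$ of the ends of $M$. Only finitely many of these covers meet $E_N$, since each that does must meet its compact frontier. So one of them meets $E_N$ in a non-compact set. The product $\widehat S\times[0,\infty)$ has only one end, so all but a compact part of it lies in $E_N$. But $\widehat S\times\{0\}\subset K_N$ misses $E_N$. Hence $\widehat S$ is compact, and $\varphi$ does not vanish on $H$, a contradiction. So $N$ has no degenerate end, and Lemma \ref{finite} applies.
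\end{proof}

\subsection{Walls}
Let $\Sigma\subset K$ be a properly embedded two-sided $\pi_1$-injective surface, transverse to $\partial P$. Extend it by flowing the part of $\partial\Sigma$ that lies in each end surface. The boundary of the result is a proper $1$-cycle in $\overline Q$, and we cone this off by vertical rays. We obtain a proper map to $M$ of a surface without boundary, which meets $\Int K$ only in $\Sigma$.

Each component $\omega$ of the preimage of $\Sigma$ in $\til K\subset X$ thus extends to a locally finite $2$-cycle $W_\omega$ in $X$, its \emph{wall}. By properness, any sequence of distinct walls escapes. Take $o$ in $\Int\til K$ and off these components. Each $\omega$ separates $\til K$. Its \emph{far side} $\til K_\omega$ is the closed side that does not contain $o$.

The intersection number with $W_\omega$ of a path from $o$ to $x$ depends only on $x\in X\setminus W_\omega$, and is locally constant there. We call it the \emph{index} of $x$. Computing with paths in $\Int\til K$ shows that the index is $1$ on the interior of $\til K_\omega$ and $0$ on the interior of the other side.

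Now choose $\Sigma$ incompressible and dual to $\varphi$ \cite[Chapter 6]{He}. The surfaces $\omega$ cut $\til K$ into closed \emph{chambers}. The stabilizers of the surfaces and of the chambers are finitely generated and lie in $\ker\varphi$. By Lemma \ref{cover} they are geometrically finite on $X$.

\begin{prop}\label{wall}
For every sequence of distinct components $\omega_n$, the far sides $\til K_{\omega_n}$ escape and their Euclidean diameters tend to $0$.
\end{prop}

\begin{proof}
We first check that the surfaces $\omega$ form a shrinking family. They fall into finitely many orbits. If the stabilizer $H$ of $\omega$ is elementary, then $\omega$ is at bounded Hausdorff distance from a point, an axis, or a subset of a lifted cusp. Otherwise, suppose that a geodesic joining points of $\omega$ meets a fixed compact set at $z$. Then $z$ is at bounded distance from $CH(H)$ and from $X_0$. By Lemma \ref{cusp}(4) and geometrical finiteness, $z$ is at bounded distance from $\omega$. So geodesics joining points of escaping surfaces escape.

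Each point of $W_\omega$ is joined to $\omega$, inside $W_\omega$, by at most a track and a vertical ray. These also form shrinking families. So the Euclidean diameter of $W_{\omega_n}$ tends to $0$.

Therefore $W_{\omega_n}$ lies in a Euclidean ball $B_n$ centered on $\partial X$, with radius tending to $0$. For large $n$ the set $X\setminus B_n$ is connected and contains $o$, so the index vanishes on it. Hence $\til K_{\omega_n}\subset\overline{B_n}$.
\end{proof}

\subsection{The Main Theorem}

\begin{theorem}\label{main}
Let $\Gamma$ be a finitely generated torsion-free discrete group of isometries of a pinched Hadamard 3-manifold $X$. Let $\Gamma$ also act on $\Hyp^3$ as a geometrically finite Kleinian group, so that every element parabolic on $\Hyp^3$ is parabolic on $X$. Then the Cannon-Thurston map exists.
\end{theorem}

\begin{proof}
If $M_0$ is compact, every parabolic on $X$ lies in a copy of $\Z^2$. The two actions then have the same parabolics, and (G1) applies. Otherwise Lemma \ref{genus} puts us in the setting above. By (G2) it suffices to treat the reference action, whose limit set we denote by $\Lambda_0$.

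After a small deformation, the reference action is not Fuchsian. Its convex hull $\mathcal C\subset\Hyp^3$ is then a copy of $\til K$, together with the vertical rays over the preimage of $P$. Define an equivariant map $\phi:\mathcal C\to X$ to be the identity on $\til K$ and to send vertical rays isometrically to vertical rays. We show that $\phi$ extends continuously to $\mathcal C\cup\Lambda_0$. For $Z\subset\til K$, let $Z^+\subset\mathcal C$ be $Z$ together with the vertical rays that start in it.

\smallskip
\noindent{\bf Step 1: One chamber.} Let $Z$ be a chamber, with stabilizer $H$. Since $H$ is cocompact on $Z$ and geometrically finite for both actions, (G1) extends $\phi|_Z$ continuously to the limit set $\Lambda_0(H)$.

Suppose that $x_n\in Z^+$ converges to $\xi\in\Lambda_0$. Let $x_n'\in Z$ be the foot of the vertical ray through $x_n$, or $x_n$ itself if $x_n\in Z$. After passing to a subsequence there are two cases. If $x_n'$ escapes, then so do the vertical rays, in both spaces. Then $x'_n\to\xi$, and $\phi(x_n)$ converges to the value given by (G1). If $x_n'$ is bounded, then $\xi$ is a parabolic fixed point of $\Gamma$, and $\phi(x_n)$ converges to the corresponding fixed point in $\partial X$.

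If both cases occur for the same $\xi$, then $\xi$ is a non-conical point of $\Lambda_0(H)$. It is therefore fixed by a parabolic of $H$, and the two limits agree by equivariance. So $\phi$ extends continuously to the closure of $Z^+$.

\smallskip
\noindent{\bf Step 2: Assembling the chambers.} Let $x_n,y_n\in\mathcal C$ converge to the same point $\xi\in\Lambda_0$. The hyperbolic segments $[x_n,y_n]\subset\mathcal C$ converge uniformly to $\xi$. Fix $\eta>0$. By Proposition \ref{wall}, and since vertical rays form a shrinking family, $\phi(\til K_\omega^+)$ has Euclidean diameter less than $\eta$ for all but finitely many $\omega$.

The chambers are the vertices of a tree. So there is a connected union $\mathcal T=Z_1^+\cup\dots\cup Z_k^+$, containing the base point, such that each component of $\mathcal C\setminus\mathcal T$ lies in one of these small sets $\til K^+_\omega$.

If $[x_n,y_n]$ misses $\mathcal T$, then $|\phi(x_n)-\phi(y_n)|<\eta$. Otherwise the parts before its first point and after its last point in $\mathcal T$ each have image of diameter less than $\eta$. Between these two points, pass repeatedly to the last point of the segment in the current $Z_i^+$. This takes at most $k$ steps, each with both ends in one $Z_i^+$. By Step 1, the Euclidean distance between the images of the two ends of each step tends to $0$.

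Hence $\limsup|\phi(x_n)-\phi(y_n)|\le2\eta$. As $\eta$ is arbitrary, $\phi$ extends continuously to $\xi$. Restricting to an orbit proves the theorem.
\end{proof}

\section{Surface Groups and Limit Sets}

\subsection{Surfaces With or Without Punctures}

\begin{theorem}\label{surface}
Let $S^h$ be a complete hyperbolic surface of finite area and $M=X/\Gamma$ a complete 3-manifold of pinched negative curvature. Let $i:S^h\to M$ be a homotopy equivalence sending a neighborhood of each puncture properly into a cusp. Then the lift $\til i:\Hyp^2\to X$ extends continuously to the compactifications.
\end{theorem}

\begin{proof}
Apply Theorem \ref{main} to the Fuchsian action of $\Gamma$. Outside a family of small horodisks that action is cocompact, so $\til i$ has the same boundary values there as the map of orbits.

Let $x_n\to\xi$ lie in the horodisks, and let $x_n'$ be the nearest points on the bounding horocycles. Suppose first that $x_n'$ escapes. Then $x_n'\to\xi$. The pairs $\{\til i(x_n),\til i(x_n')\}$ escape and each lies in one lifted cusp, so the two image sequences have the same limit. Suppose instead that $x_n'$ is bounded. Then $\xi$ is a parabolic fixed point, and $\til i(x_n)$ tends to the corresponding fixed point in $\partial X$. That point is the image of $\xi$.
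\end{proof}

\subsection{Local Connectivity}

\begin{theorem}\label{lc}
If the limit set $\Lambda$ of a finitely generated torsion-free discrete group of isometries of a pinched Hadamard 3-manifold is connected, then it is locally connected.
\end{theorem}

\begin{proof}
If $M_0$ is compact, then $\Lambda=\partial X$. Otherwise use the notation of Section 7. The set $\Lambda_0$ need not be connected, so we enlarge it to a Peano continuum.

We first show that the surface $S$ of a non-degenerate end is incompressible. Suppose that $\Sigma$ is a compressing disk, with boundary off the collar used in Theorem \ref{flow}, and let $\omega$ be a lift. The wall $W_\omega$ consists of a compact set and a compact family of rays leading directly away from a convex neighborhood of $CH(\Gamma)$. So its closure misses $\Lambda$, and the index extends to a locally constant function on $\Lambda$. Since $\Sigma$ is essential, both sides of $\omega$ in $\til K$ are unbounded. The index therefore takes both values on $\Lambda$, which contradicts connectedness.

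The components of $\Omega=S^2\setminus\Lambda_0$ correspond to the lifts of the end surfaces. Let $\Omega'$ be the union of those that belong to non-degenerate ends of $M$, and put $\mathcal Z=S^2\setminus\Omega'$. Each component of $\Omega'$ is simply connected, so $\mathcal Z$ is a continuum. The boundary of each component is the limit set of a geometrically finite surface group, and so is a continuous image of a circle by (G2). The components fall into finitely many orbits, and the translates of the convex hull of a geometrically finite subgroup escape. So the diameters of the components tend to $0$. By Whyburn's criterion \cite[Chapter VI]{Wh}, these two properties make $\mathcal Z$ locally connected.

Let $p:\Omega\to\partial\mathcal C$ be the nearest point retraction; it extends continuously by the identity on $\Lambda_0$. For $w\in\Omega\setminus\Omega'$, the point $\phi(p(w))$ lies on a lifted surface of a degenerate end, or on a vertical ray over the boundary of such a surface. Let $\psi(w)\in\Lambda$ be the endpoint of the track or vertical ray that starts there. On the boundary of the surface the two definitions agree, as both give the parabolic point. By Theorem \ref{flow}(1), $\psi$ is continuous on $\Omega\setminus\Omega'$.

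On $\Lambda_0$, let $\psi$ be the extension of $\phi$. If $w_n\in\Omega\setminus\Omega'$ tends to $\xi\in\Lambda_0$, then $\phi(p(w_n))\to\psi(\xi)$. The tracks and rays starting at these points escape, by properness. They belong to shrinking families, so $\psi(w_n)\to\psi(\xi)$.

Thus $\psi:\mathcal Z\to\Lambda$ is a continuous surjection from a Peano continuum, and $\Lambda$ is locally connected.
\end{proof}

\end{document}
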